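\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}\newcommand{\fk}{\mathfrak k}
\newcommand{\fu}{\mathfrak u}\newcommand{\fq}{\mathfrak q}
\newcommand{\fgl}{\mathfrak{gl}}\newcommand{\fosp}{\mathfrak{osp}}
\newcommand{\fso}{\mathfrak{so}}\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}\newcommand{\ka}{\kappa}
\newcommand{\te}{\tilde e}\newcommand{\tf}{\tilde f}
\newcommand{\ot}{\otimes}
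\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}

\title{\large Combinatorics of Primitive Ideals for the
Lie Superalgebras $\fq(n)$ and $\fosp(m,2n)$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every primitive ideal in the enveloping algebra of a classical Lie
superalgebra is the annihilator $J(\la)$ of a simple highest weight module.
We study when $J(\la)=J(\mu)$ for the queer and orthosymplectic series.

For $\fq(n)$ we give a complete answer, for all complex weights, in terms of
cap diagrams. In particular the primitive ideals attached to integral (resp.\
half-integral) weights are in bijection with the orthogonal (resp.\
symplectic) tableaux with $n$ boxes. The shape of the tableau gives the
associated variety.

For $\fosp(m,2n)$, and also for $\fgl(m,n)$, we show that an inclusion
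$J(\la)\subseteq J(\mu)$ is equivalent to an inclusion between two explicit
primitive ideals for an ordinary classical Lie algebra. When $m$ is even the
orthosymplectic result holds up to the diagram automorphism.
\end{abstract}

\section{Introduction.}

The primitive ideals in the enveloping algebra of $\fgl(n)$ were classified by
A.~Joseph in 1978, using the Robinson--Schensted algorithm \cite{Jo}. The other
classical Lie algebras were treated by Barbasch and Vogan \cite{BV} and by
Garfinkle \cite{Ga}. The inclusions between primitive ideals are given by the
left Kazhdan--Lusztig order, see \cite{V2}, \cite{Ja}.

Now let $\fg$ be a classical complex Lie superalgebra. Write $L(\la)$ for the
simple module with highest weight $\la$, and $J(\la)$ for its annihilator in
$U(\fg)$. In 1992 Musson proved that every primitive ideal of $U(\fg)$ has the
form $J(\la)$, see \cite{M1} and also \cite{CMa}. To classify primitive ideals
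one must therefore decide when $J(\la)=J(\mu)$. In contrast to the case of Lie
algebras, an atypical central character can belong to infinitely many of them.

Letzter solved the problem for superalgebras of type I \cite{Let}. This covers
$\fgl(m,n)$, $\fosp(2,2n)$ and the periplectic series. The answer is also known
for $\fosp(1,2n)$ \cite{M2}, for strongly typical characters of basic
superalgebras \cite{Go}, and for generic weights and some algebras of small
rank \cite{Ma}, \cite{CMa}. For basic $\fg$, Coulembier described the inclusions
by a preorder defined from the composition factors of twisted simple modules
\cite{Co}, and proved a conjecture of \cite{CMu} for $\fgl(m,n)$. As far as we
know, no analog of the tableau algorithms has been found for the two remaining
infinite series, namely $\fq(n)$ and $\fosp(m,2n)$ with $m\ge3$.

For finite dimensional $\fgl(m,n)$-modules, Musson and Serganova showed how
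composition factors and extensions are read off from moves on weight and cap
diagrams \cite{MS}. We use moves of a similar kind for arbitrary highest
weights. A weight of $\fq(n)$ has one cap diagram for each complex number $\ga$,
and this diagram defines two operators $\te_\ga,\tf_\ga$. Theorem A says that
$J(\la)=J(\mu)$ exactly when these operators do not distinguish $\la$ from $\mu$.
Although the even part of $\fq(n)$ has type $A$, the resulting insertion
algorithms for integral and half-integral weights have types $B_\infty$ and
$C_\infty$.

For $\fosp(m,2n)$ and $\fgl(m,n)$ we replace each odd coordinate of $\la+\rho$ by
a long string of consecutive even coordinates with one gap. This produces a
weight of an ordinary Lie algebra. Theorem B says that the replacement
preserves and reflects inclusions of primitive ideals. Thus equalities are
decided by the classical tableau algorithms, and inclusions by the ordinary
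Kazhdan--Lusztig order. For $\fosp(2m,2n)$ the theorem does not distinguish an
ideal from its image under the diagram automorphism. We do not determine the
inclusions for $\fq(n)$, and we do not treat the exceptional superalgebras.

Section 2 contains the definitions and the statement of Theorem A. In Section 3
we show that the operators act on primitive ideals, and in Section 4 we finish
the proof of Theorem A. Theorem B is stated in Section 5 and proved in
Section 6. Some intermediate results are close to known ones. We prove them
directly, and discuss their origins in Remark \ref{credit}.

All modules and ideals are $\Z_2$-graded, and a primitive ideal is the
annihilator of a simple graded module. We do not distinguish a module from its
parity shift. The even part of $\fg$ is denoted $\fg_0$.

\section{A Combinatorial Criterion.}

In Sections 2--4 we take $\fg=\fq(n)$. A weight $\la=(\la_1,\dots,\la_n)\in\C^n$ is
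regarded as a {\it word} with {\it letters} $\la_i$. Fix $\ga\in\C$, which we call a
{\it color}. Attach signs to a letter $a$ as follows.
\[
\begin{array}{llll}
\ga\ne0:& +\ \text{ if }a(a+1)=\ga,& -\ \text{ if }a(a-1)=\ga;&\\[3pt]
\ga=0:& {+}{+}\ \text{ if }a=-1,& {+}{-}\ \text{ if }a=0,& {-}{-}\ \text{ if }a=1.
\end{array}
\]
Other letters carry no signs. Write the signs of $\la_1,\dots,\la_n$ on a line in
this order. Join a $-$ by a cap to a $+$ on its right if all signs between them
have already been joined, and repeat as long as possible. The result is the
{\it cap diagram of color} $\ga$. The remaining signs are {\it free}, and they form
a sequence $+\dots+-\dots-$.

Let $\varphi_\ga(\la)$ be the number of free signs $+$. It equals the largest
value of (number of $+$) minus (number of $-$) on an initial segment of the line,
the empty segment included. Define $\tf_\ga\la$ by adding $1$ to the letter that
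carries the last free $+$. Define $\te_\ga\la$ by subtracting $1$ from the letter
that carries the first free $-$. If there is no such sign the operator is
undefined. In color $\ga$ each operator changes only the sign in question, so
$\tf_\ga\la=\mu$ if and only if $\te_\ga\mu=\la$.

A word is {\it positive} if all its letters have positive real part. Order each
coset $K$ of $\Z$ in $\C$ by real parts. For a positive word $\la$, let $P_K(\la)$ be
the tableau obtained by Robinson--Schensted row insertion of the letters of $\la$
that lie in $K$. Let $P(\la)$ be the family of all the $P_K(\la)$.

\begin{thmA}
For $\la,\mu\in\C^n$ the following are equivalent.
\begin{itemize}
\item[(a)] $J(\la)=J(\mu)$ in $U(\fq(n))$.
\item[(b)] A product of operators $\te_\ga,\tf_\ga$ of arbitrary colors is defined
on $\la$ if and only if it is defined on $\mu$.
\item[(c)] Some product of these operators carries $\la$ and $\mu$ to positive
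words $\la'$ and $\mu'$ with $P(\la')=P(\mu')$.
\end{itemize}
Moreover let $\la'$ be any positive word obtained from $\la$ by the operators, and
let $\nu$ be the partition of $n$ whose columns are those of all the tableaux
$P_K(\la')$. Then the associated variety of $J(\la)\cap U(\fgl(n))$ is the closure
of the nilpotent orbit of Jordan type $\nu$.
\end{thmA}

Lemma \ref{positive} gives an explicit product that makes a word positive. The
proof of the theorem shows that (c) can be tested with any product that makes
both words positive. So the criterion is a finite algorithm.

\begin{example}
The signs of color $0$ for $(1,-1,0)$ are ${-}{-}\;{+}{+}\;{+}{-}$. There are two
nested caps, and the free $+$ belongs to the last letter. Applying
$\tf_0,\tf_2,\tf_0,\tf_0$ in turn we obtain
\begin{align*}
(1,-1,0)&\to(1,-1,1)\to(2,-1,1)\to(2,0,1)\to(2,1,1),\\
(-2,2,0)&\to(-2,2,1)\to(-1,2,1)\to(0,2,1)\to(1,2,1).
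\end{align*}
The last two words have the same tableau, of shape $(2,1)$. Hence
$J(1,-1,0)=J(-2,2,0)$, although these weights are not permutations of each other.
\end{example}

On $\Z^n$ (resp.\ $(\frac12+\Z)^n$) our operators define the $n$th tensor power of
the crystal of the vector representation of type $B_\infty$ (resp.\ $C_\infty$),
with the factors in the order opposite to that of \cite{KN}. Condition (b) says
that $\la$ and $\mu$ occupy the same place in isomorphic connected components.
Lecouvey's insertion algorithm \cite{Lec} maps the words of length $n$ onto the
Kashiwara--Nakashima tableaux of this type with $n$ boxes, and its fibers are
the classes of this relation. So we have the following analog of Joseph's
theorem.

\begin{corollary}
Insertion induces a bijection from $\{J(\la)\,|\,\la\in\Z^n\}$ to the set of
Kashiwara--Nakashima tableaux of type $B_\infty$ with $n$ boxes. The same holds
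for $\{J(\la)\,|\,\la\in(\frac12+\Z)^n\}$ and type $C_\infty$.
\end{corollary}

\section{Annihilators and the Natural Module.}

The first lemma is standard, and applies to all superalgebras in this paper.
Let $\fg=\fu^-\oplus\fl\oplus\fu$ be the decomposition defined by a dominant
element of the even part of the Cartan subalgebra. Let $\pi:U(\fg)\to U(\fl)$ be
the projection along $\fu^-U(\fg)+U(\fg)\fu$. The top eigenspace of this element
in $L(\la)$ is a simple $\fl$-module, whose annihilator we denote by $J_\fl(\la)$.

\begin{lemma}\label{levi}
We have
\begin{equation}\label{HC}
J(\la)=\{a\in U(\fg)\,|\,\pi(bab')\in J_\fl(\la)\text{ for all }b,b'\in U(\fg)\}.
\end{equation}
In particular $J_\fl(\la)\subseteq J_\fl(\mu)$ implies $J(\la)\subseteq J(\mu)$.
\end{lemma}
\begin{proof}
On the top eigenspace, $\pi(a)$ acts as $a$ followed by projection onto this
eigenspace. The eigenspace generates $L(\la)$, and no nonzero submodule projects
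to zero.
\end{proof}

For $\fq(n)$ it follows that an inclusion of annihilators persists when the same
letters are added on the left and on the right of both words.

Put $\tau=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$\ka=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in
$\End\C^{1|1}$. Then $\fg=\fq(n)$ has basis $e_{ij}=E_{ij}\ot1$,
$\bar e_{ij}=E_{ij}\ot\ka$, acting on $V=\C^n\ot\C^{1|1}$. The Cartan subalgebra
$\fh$ is spanned by the $e_{ii}$ and $\bar e_{ii}$. An $\fh$-module of weight $\la$
is a module over a Clifford algebra with $\bar e_{ii}^2=\la_i$. It is semisimple
if and only if $\bar e_{ii}$ acts as zero whenever $\la_i=0$. A vector is
{\it primitive} if it is killed by $e_{ij}$ and $\bar e_{ij}$ for all $i<j$.

Fix $L=L(\la)$. We write $w\in L\ot V$ as $(w_1,\dots,w_n)$ with
$w_i\in L\ot\C^{1|1}$. On the latter space $e_{ij},\bar e_{ij}$ act through the
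first factor and $\tau,\ka$ through the second. By the sign rule $\ka$
anticommutes with $\bar e_{ij}$. The action of $\fg$ on $L\ot V$ is
\begin{equation}\label{action}
(e_{ij}\cdot w)_k=e_{ij}w_k+\delta_{ik}w_j,\qquad
(\bar e_{ij}\cdot w)_k=\bar e_{ij}w_k+\delta_{ik}\ka w_j .
\end{equation}
Following Sergeev \cite{Se}, define $x\in U(\fg)\ot\End V$ by
\[
(xw)_j=\sum_i x_{ji}w_i,\qquad x_{ji}=\tau(e_{ij}-\ka\bar e_{ij}).
\]
It commutes with the action (\ref{action}). Let $H=L_\la\ot\C^{1|1}$, and let $x_j$
be the restriction of $x_{jj}$ to $H$. Then
\begin{equation}\label{xj}
x_j^2=\la_j(\la_j+1),\qquad \tau(x_j-\ka x_j\ka)=2\la_j .
\end{equation}
If $\la_j\neq0$, the second equation shows that $x_j$ is not a scalar, so its
minimal polynomial is $z^2-\la_j(\la_j+1)$. If $\la_j=0$, then $x_j=0$.

For $y\in H$ let $y^{(j)}\in L\ot V$ have $j$th component $y$ and all other
components zero. Let $M_j$ be the submodule generated by $H^{(1)},\dots,H^{(j)}$.
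These spaces already generate it under the negative root vectors. We have
$M_n=L\ot V$, and $M_j$ contains the whole weight space of weight $\la+\ep_j$. Also
\begin{equation}\label{quot}
xy^{(j)}-(x_jy)^{(j)}=\sum_{i<j}\bigl(e_{ji}\cdot(\tau y)^{(i)}
+\bar e_{ji}\cdot(\tau\ka y)^{(i)}\bigr)\in M_{j-1}.
\end{equation}

If $e_{ij}\cdot w=\bar e_{ij}\cdot w=0$, then (\ref{action}) gives
\begin{equation}\label{prim}
x_{ji}w_i=0,\qquad x_{ji}\tau w_i=-2w_j .
\end{equation}
Suppose that $w\neq0$ is a primitive weight vector. By (\ref{action}) its last
nonzero component $w_j$ lies in $H$, so $w$ has weight $\la+\ep_j$. Hence a
primitive vector of weight $\la+\ep_j$ is determined by its $j$th component. By
(\ref{prim}) and (\ref{xj}),
\begin{equation}\label{lead}
(xw)_j=x_jw_j,\qquad x^2w=\la_j(\la_j+1)w .
\end{equation}

\begin{lemma}\label{minpol}
If $s^2=\ga$, the multiplicity of $s$ as a root of the minimal polynomial of $x$
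on $M_j$ is $\varphi_\ga(\la_1,\dots,\la_j)$.
\end{lemma}
\begin{proof}
Expand $(z-x)^{-1}$ in powers of $z^{-1}$. For $y\in H$ put
$w=(z-x)^{-1}y^{(j)}$, and define $G_j\in(\End H)[[z^{-1}]]$ by $G_jy=w_j$.
For $i<j$ we have $e_{ij}\cdot y^{(j)}=y^{(i)}$ and
$\bar e_{ij}\cdot y^{(j)}=(\ka y)^{(i)}$. Since $x$ commutes with $\fg$,
\[
e_{ij}w_i+w_j=G_iy,\qquad \bar e_{ij}w_i+\ka w_j=G_i\ka y .
\]
Thus $x_{ji}w_i=\tau(G_i-\ka G_i\ka)y$. For $i>j$ we have $w_i=0$ by weights. So
\[
(z-x_j)G_j=1+\sum_{i<j}\tau(G_i-\ka G_i\ka).
\]
Using (\ref{xj}) and induction on $j$ we obtain
\[
G_j=(z-x_j)^{-1}\prod_{i<j}\frac{z^2-\la_i(\la_i-1)}{z^2-\la_i(\la_i+1)} .
\]
The order of the pole of $G_j$ at $s$ is therefore the number of signs $+$ of
color $\ga$ on $\la_1,\dots,\la_j$, minus the number of signs $-$ on
$\la_1,\dots,\la_{j-1}$.

It remains to show that a polynomial $f(x)$ kills $M_j$ if and only if
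$f(z)G_1,\dots,f(z)G_j$ have no poles. The coefficient of $z^{-k-1}$ in $f(z)G_i$
sends $y$ to $(x^kf(x)y^{(i)})_i$, so the condition is necessary. Conversely
suppose it holds, and that $f(x)$ kills $M_{i-1}$ for some $i\le j$. Then
$f(x)y^{(i)}$ is primitive of weight $\la+\ep_i$, and its $i$th component is zero.
Hence $f(x)$ kills $M_i$.
\end{proof}

\begin{lemma}\label{free}
If $L\ot V$ has a nonzero primitive vector of weight $\la+\ep_j$, then $\la_j$
carries a free $+$ of color $\ga=\la_j(\la_j+1)$.
\end{lemma}
\begin{proof}
Let $w$ be such a vector. By (\ref{lead}) and Lemma \ref{minpol},
$\varphi_\ga(\la_1,\dots,\la_j)\geq1$.

We claim that this number is at least $2$ if $\ga=0$, $\la_1=0$ and $j>1$.
Replacing $w$ by $xw$ if necessary, assume that $xw=0$. The primitive vector
$\bar e_{11}\cdot w$ has $j$th component $\bar e_{11}w_j=0$, so it vanishes. Thus
$e_{1k}\cdot w=\bar e_{1k}\cdot w=0$ for all $k\geq1$. By (\ref{prim}),
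$x(\tau w_1,0,\dots,0)=-2w$. Hence $x$ has a nilpotent Jordan block of size at
least $2$ on $M_j$, and the claim follows from Lemma \ref{minpol}.

For $i\leq j$ consider the subalgebra $\fq(n-i+1)$ in the lower right corner.
Under this subalgebra $L_\la$ generates a direct sum $L'$ of copies of
$L(\la_i,\dots,\la_n)$. The vector $(w_i,\dots,w_n)$ is primitive for the subalgebra,
and its components lie in $L'\ot\C^{1|1}$. So the above applies to this shorter
word, and gives
\begin{equation}\label{factor}
\varphi_\ga(\la_i,\dots,\la_j)\geq1,\quad\text{with strict inequality if }
\ga=\la_i=0\text{ and }i<j .
\end{equation}
Suppose the last $+$ of $\la_j$ were joined to a $-$ of $\la_i$, so that $i<j$. Then
$(\la_i,\dots,\la_j)$ would have exactly one free $+$ if $\ga=\la_i=0$, and none
otherwise. This contradicts (\ref{factor}).
\end{proof}

\begin{proposition}\label{top}
Suppose $\varphi_\ga(\la)>0$ and $s^2=\ga$. Write the minimal polynomial of $x$ on
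$L\ot V$ as $(z-s)f(z)$. Then $Y=f(x)(L\ot V)$ is a nonzero direct sum of copies
of $L(\tf_\ga\la)$.
\end{proposition}
\begin{proof}
Let $\mu=\tf_\ga\la=\la+\ep_k$. Clearly $Y\neq0$, and $x$ acts on $Y$ as $s$. By Lemma
\ref{minpol}, $f(x)$ kills $M_{k-1}$, so all weights of $Y$ are $\leq\mu$. Suppose $Y$
has a nonzero primitive vector of weight $\la+\ep_j$. Then $j\geq k$, and
$\la_j(\la_j+1)=\ga$ by (\ref{lead}). Since $\la_k$ carries the last free $+$, Lemma
\ref{free} gives $j=k$.

Next let $N$ be a simple quotient of $Y$. Take the least $j$ such that $f(x)M_j$ has
nonzero image in $N$. Then $j\geq k$, the highest weight of $N$ is $\la+\ep_j$, and
$\la_j(\la_j+1)=\ga$ by (\ref{quot}). The usual contravariant duality preserves
characters and commutes with tensor products, so it fixes $N$ and $L\ot V$. Hence
$N$ embeds in $L\ot V$, and again $j=k$. It follows that $Y$ is generated by $Y_\mu$.

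Finally $w\mapsto w_k$ embeds $Y_\mu$ in the kernel of $x_k-s$ on $H$. If $\mu_i=0$ and
$i\ne k$, then $\bar e_{ii}$ kills $H$. If $\mu_k=0$, then $s=0$ and
$x_k=-\tau\ka(\bar e_{kk}+\ka)$, so $\bar e_{kk}$ kills $Y_\mu$ by (\ref{action}). Thus
$Y_\mu$ is a semisimple $\fh$-module. Each of its simple summands generates a
simple $\fg$-module, because $Y$ has no primitive vectors of lower weight.
\end{proof}

\begin{corollary}\label{crystal}
Suppose $J(\la)=J(\mu)$. If $\tf_\ga\la$ is defined, then so is $\tf_\ga\mu$, and
$J(\tf_\ga\la)=J(\tf_\ga\mu)$. The same holds for $\te_\ga$.
\end{corollary}
\begin{proof}
The annihilator of $L\ot V$ in $U(\fg)\ot\End V$ is $J(\la)\ot\End V$. So the
minimal polynomial of $x$, and the annihilator of $Y$ in $U(\fg)$, depend only on
$J(\la)$. Now use Lemma \ref{minpol} and Proposition \ref{top}.

Put $i'=n+1-i$. Twisting by the automorphism $e_{ij}\mapsto-e_{j'i'}$,
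$\bar e_{ij}\mapsto\sqrt{-1}\,\bar e_{j'i'}$ sends $L(\la)$ to
$L(-\la_n,\dots,-\la_1)$. This reverses every cap diagram and interchanges $+$ and
$-$. So the statement for $\te_\ga$ follows from that for $\tf_\ga$.
\end{proof}

\section{Positive Words and Tableaux.}

\begin{lemma}\label{positive}
Every word can be made positive by a product of operators $\tf_\ga$.
\end{lemma}
\begin{proof}
Choose $R>\max_i|\la_i|$. The operators never decrease a letter. Suppose we have
arranged that $\operatorname{Re}\la_i>R+2(n-i)$ for all $i<j$, while this fails for
$j$. Put $\ga=\la_j(\la_j+1)$. The only letters that carry a $-$ of color $\ga$ are
$\la_j+1$ and $-\la_j$, and neither occurs before position $j$. So the signs $+$ of
$\la_j$ are free. Applying $\tf_\ga$ as often as possible therefore increases $\la_j$
by at least $1$. Repeat until the inequality holds for $j$, and pass to $j+1$.
\end{proof}

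Let $\operatorname{Re}a>0$ and $\ga=a(a+1)$. In a positive word the letters $a$ carry
a $+$ of color $\ga$, the letters $a+1$ carry a $-$, and there are no other signs.
So on the letters of a given coset we obtain the usual type $A$ operators. We
use the following standard facts, see \cite{Lo}, Chapter 5.

The operators commute with insertion, and insertion identifies each connected
component with the set of all tableaux of one shape. A component contains a
unique word on which no $\te_\ga$ with such a color is defined, and the tableau
of this word is determined by its content. Two words have the same tableau if
and only if they are connected by Knuth relations. Such a relation replaces
three consecutive letters, whose tableau has shape $(2,1)$, by the other word
with that tableau.

\begin{lemma}\label{small}
Suppose $a$ and $b$ have positive real part.
\begin{itemize}
\item[(a)] If $a-b$ is not a positive integer, then $J(a,b)\subseteq J(b,a)$.
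\item[(b)] $J(a,a+1,a)=J(a+1,a,a)$.
\end{itemize}
\end{lemma}
\begin{proof}
We use two facts about $\fq(2)$, see \cite{Ma}. When $a+b\ne0$, the only weights
with the same central character as $(a,b)$ are $(a,b)$ and $(b,a)$. Also
$L(a+1,a)$ is finite dimensional.

(a) By the first fact, the Verma module $M$ induced from a simple $\fh$-module of
weight $(a,b)$ is simple. Its weight $(a-k,b+k)$ has multiplicity $d$ for $k=0$ and
$2d$ for $k>0$, where $d>0$. Let $M'$ be the localization of $M$ at the powers of
$e_{21}$. Since $J(a,b)$ is stable under the locally nilpotent operator
$\operatorname{ad}e_{21}$, it kills $M'$. All the weights $(a-k,b+k)$, $k\in\Z$, have
multiplicity $2d$ in $M'$. So $M'/M$ has lowest weight $(a,b)$. Twist this module by
the permutation matrix in $GL(2)$. The twist preserves ideals, and the resulting
module has $L(b,a)$ as a subquotient.

(b) By (a) and Lemma \ref{levi}, $J(a,a+1,a)\subseteq J(a+1,a,a)$. A proper
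inclusion of primitive ideals lowers the Gelfand--Kirillov dimension of the
quotient, since the larger ideal contains an element that is regular modulo the
smaller one.

For $n=3$, the dimension of $U(\fg)/J(\la)$ is the largest dimension of
$U(\fg_0)/\Ann N$, where $N$ is a $\fg_0$-composition factor of $L(\la)$. The latter is
$0$ if $N$ is finite dimensional, $6$ if $N$ is a Verma module, and $4$ otherwise. Now
$L(a+1,a,a)$ is infinite dimensional, because $L(a,a)$ is. On the other hand
$e_{32}$ acts locally nilpotently on $L(a,a+1,a)$ by the second fact, so no $N$ for
this module is a Verma module. Thus both dimensions equal $4$, and the ideals
coincide.
\end{proof}

\begin{lemma}\label{knuth}
If $\la$ and $\mu$ are positive and $P(\la)=P(\mu)$, then $J(\la)=J(\mu)$.
\end{lemma}
\begin{proof}
By Lemmas \ref{levi} and \ref{small}(a), adjacent letters from different cosets
may be interchanged. So by Lemma \ref{levi} it is enough to treat the two sides
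of a Knuth relation, with $n=3$. A common product of operators carries them to
$(a,a+1,a)$ and $(a+1,a,a)$, where $a$ is the least positive letter of their coset.
Apply Lemma \ref{small}(b), and go back using Corollary \ref{crystal}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Corollary \ref{crystal} shows that (a) implies (b). Together with Lemma
\ref{knuth} it shows that (c) implies (a).

Assume (b). This condition is preserved when the same operator is applied to
both words. By Lemma \ref{positive}, used first for $\la$ and then for $\mu$, we may
assume both words are positive. Apply to both of them operators $\te_{a(a+1)}$
with $\operatorname{Re}a>0$ until none is defined. In each resulting word,
$\varphi_{a(a+1)}$ is the number of letters $a$ minus the number of letters $a+1$. By
(b) these words have the same content, and hence the same tableaux. Therefore
$P(\la)=P(\mu)$, which proves (c).

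It remains to find the associated variety. It is unchanged by $\tf_\ga$, because
$L(\tf_\ga\la)$ embeds in $L(\la)\ot V$, and so $L(\la)$ is a quotient of
$L(\tf_\ga\la)\ot V^*$. Hence we may replace $\la$ by $\la'$. Moving within a type $A$
component, we may also assume that the real parts of the letters are very far
apart.

As a $\fg_0$-module, the Verma module of highest weight $\la$ is filtered by Verma
modules of highest weights $\la-\beta$, where $\beta$ is a sum of distinct positive
roots. Only those with $\beta=0$ have the same central character as the simple
$\fg_0$-module $L_0(\la)$. The corresponding $\fg_0$-summand of $L(\la)$ is thus
generated by $L(\la)_\la$. It is also self-dual, so it is a sum of copies of
$L_0(\la)$. Consequently $L(\la)$ contains $L_0(\la)$, and is a quotient of
$U(\fg)\ot_{U(\fg_0)}L_0(\la)$. The latter is the tensor product of $L_0(\la)$ with a
finite dimensional $\fg_0$-module. So our variety is that of $\Ann L_0(\la)$. By the
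classical result for $\fgl(n)$ it is the closure of the orbit of type $\nu$, see
\cite{Jo}, \cite{BV}.
\end{proof}

\section{Columns and Inclusions.}

From now on $V=V_0\oplus V_1$ is a finite dimensional superspace. We define a
supergroup $G$ with Lie superalgebra $\fg$, and a module $E$, in three cases.
\begin{itemize}
\item[(A)] $G=GL(V)$ and $E=V\oplus V^*$.
\item[(B)] $G=OSp(V)$ and $E=V$, where $V_0$ is orthogonal of odd dimension and
$V_1$ is symplectic.
\item[(C)] $G=OSp(V)$ and $E=V$, where $V_0$ is symplectic and $V_1$ is orthogonal of
even dimension.
\end{itemize}
Every orthosymplectic Lie superalgebra occurs in (B) or (C).

The nonzero weights of $E$ are $\pm\ep_1,\dots,\pm\ep_r$, where in case (A) the
$\ep_j$ are the weights of $V$. Put $p_j=1$ or $-1$ according as $\ep_j$ is even or odd,
and $(\ep_i,\ep_j)=p_j\delta_{ij}$. The even and odd $\ep_j$ may be listed in any
order. The order determines a Borel subalgebra through $\ep_1>\dots>\ep_r>0$. Let
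$\rho$ be its Weyl vector.

The {\it word} of a weight $\la$ now has letters $a_j=(\la+\rho,\ep_j)$. If $p_j=-1$ the
letter is called {\it odd} and is written $\bar a_j$. In each of the three cases a
word $u$ determines $\fg$, a Borel subalgebra and a weight. So we can write $L(u)$
and $J(u)$. For a finite dimensional $\fgl(m,n)$-module and the standard Borel
subalgebra, the even (resp.\ odd) letters are, up to a common shift, the
positions of $>$ and $\times$ (resp.\ $<$ and $\times$) in the weight diagram of
\cite{MS}.

In case (C) let $\sigma$ be the diagram automorphism, which is induced by a
reflection of $V_1$, and put $I(u)=J(u)\cap\sigma J(u)$. In the other cases, and when
$V_1=0$, put $I(u)=J(u)$. Thus $I(u)$ is the largest $G$-stable ideal in $J(u)$. In
case (C), $I(u)\subseteq I(u')$ means that $J(u)$ is contained in $J(u')$ or in
$\sigma J(u')$.

Two words $u,u'$ for the same $\fg$ are {\it comparable} if for every coset $K$ of
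$\Z$ they have the same number of odd letters in $K$ (case (A)), or in $K\cup-K$
(cases (B) and (C)). This is necessary for $I(u)\subseteq I(u')$. Indeed the
inclusion forces each central character of $\fg_0$ occurring in $L(u')$ to occur,
up to $\sigma$, in $L(u)$.

Let all letters of $u$ and $u'$ have absolute value at most $R$, and let $N>R+1$. Put
\[
S=\{a\in\C\,|\ |\operatorname{Re}a|\le N,\text{ and }a\in\pm b+\Z
\text{ for some letter $b$ of $u$ or $u'$}\}.
\]
For a coset $K$ meeting $S$, the {\it column} $C_K$ is the word of even letters that
lists $K\cap S$ in decreasing order. Let $C_K\setminus b$ be this word with $b$
omitted. Define $u^\natural$ by replacing each odd letter $\bar b$ of $u$ by
$C_{b+\Z}\setminus b$. All letters of $u^\natural$ are even, so it is the word of a
weight of an ordinary Lie algebra $\fgl(k)$, $\fso(2k+1)$ or $\fsp(2k)$. For example
in case (B), with $u=(\overline{1/2},1/2)$ and $N=3$, we have $\fg=\fosp(3,2)$ and
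$u^\natural=(\frac52,\frac32,-\frac12,-\frac32,-\frac52,\frac12)$.

\begin{thmB}
There is a constant $c$, depending only on $\fg$, such that for comparable words
$u,u'$ and $N\geq c(R+1)$ we have
\[
I(u)\subseteq I(u')\quad\text{if and only if}\quad
J(u^\natural)\subseteq J(u'^{\,\natural}).
\]
\end{thmB}

In particular $I(u)=I(u')$ if and only if $J(u^\natural)=J(u'^{\,\natural})$. The last
condition is decided by the algorithms of \cite{Jo}, \cite{BV} and \cite{Ga}.

We begin with the combinatorial part of the proof. Consider the following
moves on words.
\begin{itemize}
\item[(1)] Replace $a\,\bar b$ by $\bar b\,a$ if $a\ne b$, or replace $a\,\bar a$ by
$\overline{a+1}\;(a+1)$.
\item[(2)] Interchange adjacent letters of the same parity whose difference is
not an integer.
\item[(3)] Apply a Knuth relation to three even letters from one coset.
\item[(4)] In cases (B) and (C), change the sign of the last letter, if it is even
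and not in $\frac12\Z$.
\end{itemize}
None of these changes $J(u)$. The first is an odd reflection, and does not even
change the module, see \cite{M3}. For the others apply Lemma \ref{levi} and the
known results for $\fgl(2)$, $\fgl(3)$ and $\mathfrak{sl}(2)$.

For $t\in\C$ let $Z_t$ be the word $a\,\bar a$ with $a=t-\frac12$. It corresponds to a
one dimensional module for $\fgl(1,1)$. Let $T$ be the set of $t$ such that exactly
one of $t\pm\frac12$ lies in $S$. Then $T=-T$, and
$|\operatorname{Re}t|\geq N-\frac12$ for $t\in T$. We allow one more move.
\begin{itemize}
\item[(5)] Insert $Z_t$ anywhere in the word, where $t\in T$.
\end{itemize}
Let $\approx$ be the equivalence relation generated by (1)--(5). It is preserved by
adding the same letters on the left.

\begin{lemma}\label{moves}
If $u$ and $u'$ are comparable, there are words $w$ and $\bar w$ such that
\[
wu\approx u^\natural,\quad wu'\approx u'^{\,\natural},\quad
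\bar wu^\natural\approx u,\quad \bar wu'^{\,\natural}\approx u' .
\]
\end{lemma}
\begin{proof}
Let $C=C_K$ have first letter $b^+$ and last letter $b^-$, and let $b\in K\cap S$.
Moving the odd letter across $C$ by (1) transforms
\begin{equation}\label{column}
C\,\bar b\ \text{ into }\ Z_{b^++1/2}\,(C\setminus b),\qquad
\bar b\,C\ \text{ into }\ (C\setminus b)\,Z_{b^--1/2}.
\end{equation}
So up to $\approx$ both $C\,\bar b$ and $\bar b\,C$ can be replaced by $C\setminus b$. The
words $C\,b$ and $b\,C$ have the same tableau. Letters from other cosets pass
through $C$ by (1) and (2). Hence up to $\approx$ the column $C$ commutes with every
letter, even or odd, whose value is in $S$.

In cases (B) and (C), a column $C_K$ with $K\ne-K$ can be replaced by $C_{-K}$. To do
this, move it to the end of the word, use (4) and (2) on each of its letters,
and move it back.

Let $\bar C$ list $K\cap S$ in increasing order, with odd letters. The second rule
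in (\ref{column}), applied repeatedly to shorter and shorter columns,
transforms $\bar C\,C$ into a power of $Z_{b^--1/2}$. So $\bar C\,C$ can be deleted.

Now let $w$ be the product of the columns $C_{b+\Z}$ over the odd letters $\bar b$ of
$u$. Let $\bar w$ be the product of the words $\bar C_{b+\Z}$ in the opposite order.
The first two paragraphs give $wu\approx u^\natural$ and
$wu'\approx u'^{\,\natural}$. The other two relations follow since $\bar ww$ can be
deleted.
\end{proof}

\section{Covariants and the Duflo--Serganova Functor.}

Move (5) changes the algebra $\fg$. We now define an invariant of $I(u)$ that is
preserved by this move.

A {\it covariant} is a homomorphism $\phi:E^{\ot d}\to U(\fg)$ for the adjoint
action of $\fg$. Equivalently it is a natural family of homomorphisms
$\phi_M:M\ot E^{\ot d}\to M$. We have $\phi_M=0$ exactly when the image of $\phi$
annihilates $M$. A {\it diagram covariant} is a composite
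\[
E^{\ot d}\longrightarrow(V\ot V^*)^{\ot k}\longrightarrow\fg^{\ot k}
\longrightarrow U(\fg)
\]
of a Brauer diagram (an oriented one in case (A)), the canonical projection and
multiplication. By the first fundamental theorem \cite{Se2}, \cite{LZ}, diagrams
span the $G$-homomorphisms between tensor powers of $E$. Symmetrization splits
the map from the tensor algebra of $\fg$ to $U(\fg)$. So every $G$-equivariant
covariant is a linear combination of diagram covariants. A formal linear
combination of diagrams makes sense for all $V$ at once.

Let $\Omega$ be the Casimir element, acting on $L(\la)$ as $(\la+2\rho,\la)$. On
$M\ot E$ put $x=\frac12(\Omega_{M\ot E}-\Omega_M\ot1)$. If $M$ is a Verma module, then
$M\ot E$ has a Verma filtration. On its factors $x$ acts as
\begin{equation}\label{eigen}
\pm a_j+p_j/2\ \text{ for the weight }\la\pm\ep_j,\qquad 0\ \text{ for the weight }\la.
\end{equation}
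Iterating, we get commuting operators $x_1,\dots,x_d$ on $M\ot E^{\ot d}$. For $M$ in
category $\mathcal O$, let $\Theta M$ be the sum of the generalized eigenspaces of $x$
on $M\ot E$ with eigenvalues outside $T$.

Define $\mathcal A(u)$ to be the set of formal linear combinations $\phi$ of
diagrams, for all $d$, such that $\phi_{L(u)}$ vanishes on $\Theta^dL(u)$. Put
$q=\prod_{i=1}^d\prod_{t\in T}(x_i-t)$. Then $\phi\in\mathcal A(u)$ if and only if the
$G$-equivariant covariant $\phi q^k$ has image in $I(u)$ for large $k$. Therefore
\begin{equation}\label{mono}
I(u)\subseteq I(u')\quad\text{implies}\quad\mathcal A(u)\subseteq\mathcal A(u').
\end{equation}

\begin{lemma}\label{insert}
For any words $u_1,u_2$ and $t\in T$ we have
$\mathcal A(u_1Z_tu_2)=\mathcal A(u_1u_2)$. Hence $\mathcal A$ is constant on
$\approx$-classes.
\end{lemma}
\begin{proof}
Let $\fg,E$ belong to the longer word and $\fg',E'$ to $u=u_1u_2$. Let $\alpha$ be the
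odd simple root defined by the two letters of $Z_t$, and $y$ a root vector for
$\alpha$. The Duflo--Serganova functor $M\mapsto M_y=\ker y/\operatorname{im}y$ is a
symmetric tensor functor from $\fg$-modules to $\fg'$-modules, with $E_y=E'$
\cite{DS}. So it takes $\phi_M$ to $\phi_{M_y}$ for each diagram $\phi$, and $x_i$ to
$x_i$.

The highest weight of $L=L(u_1Z_tu_2)$ is orthogonal to $\alpha$. So the highest
weight vector survives in $L_y$, and $L(u)$ is a subquotient of $L_y$. If $\phi q^k$
vanishes on $L$, it therefore vanishes on $L(u)$. This proves one inclusion.

Conversely suppose that $\psi=\phi q^k$ vanishes on $L(u)$. Put
$\psi_t=\psi\prod_i(x_i^2-t^2)$. We show that $\psi_t$ vanishes on $L(u_1Z_tu_2)$ for
every $t\in\C$. This is enough, because $T=-T$. By (\ref{HC}), with $\fl$ the Cartan
subalgebra, the assertion is a system of polynomial equations in $t$. So we may
take $t$ generic. Then (1) and (2) move $Z_t$ to the beginning of the word, and we
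may assume $u_1$ is empty.

For a $\fg'$-module $M$, let $D(M)$ be parabolically induced from the module
$Z_t\boxtimes M$ over the Levi subalgebra $\fgl(1,1)\oplus\fg'$. Then $D(M)\ot E$ has a
filtration with three factors. The middle one is $D(M\ot E')$, and on it $x$ is
induced by the operator $x$ for $\fg'$. The other two are induced from
$(Z_t\ot V_\pm)\boxtimes M$, where $V_\pm$ are the natural $\fgl(1,1)$-module and its
dual. On them $x$ acts as the scalars $\pm t$, by (\ref{eigen}). Since $t$ is generic,
the image $Y$ of $\prod_i(x_i^2-t^2)$ on $D(L(u))\ot E^{\ot d}$ is isomorphic to
$D(L(u)\ot E'^{\,\ot d})$.

Grade all these modules by the identity matrix of $\fgl(1,1)$, which commutes with
$y$. The degree zero part of $D(M)$ is $Z_t\boxtimes M$. It generates $D(M)$ and is
killed by $y$. So a homomorphism $Y\to D(L(u))$ is zero as soon as its image under
the Duflo--Serganova functor is zero in degree zero. For the restriction of
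$\psi_{D(L(u))}$ to $Y$, this degree zero map factors through $\psi_{L(u)}=0$. Hence
$\psi_t$ vanishes on $D(L(u))$, and so on its quotient $L(Z_tu)$.

The last assertion now follows from (\ref{mono}).
\end{proof}

We need two partial converses to (\ref{mono}).

\begin{lemma}\label{super}
There is a constant $c$, depending only on $\fg$, such that if $N\geq c(R+1)$ then
$\mathcal A(u)\subseteq\mathcal A(u')$ implies $I(u)\subseteq I(u')$.
\end{lemma}
\begin{proof}
In this proof ``bounded'' means at most $R+1$ times a constant depending only on
$\fg$. Suppose $I(u)\not\subseteq I(u')$. Then $(I(u)+J(u'))/J(u')$ is a nonzero
Harish-Chandra bimodule over $\fg_0$. Its left and right central characters occur
in $L(u')$, so they are represented by weights of bounded norm. A simple
Harish-Chandra bimodule with central characters represented by $\xi$ and $\eta$
contains a $\fg_0$-type with extremal weight $v\xi-\eta$, for some $v$ in the Weyl
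group \cite{Ja}. Let $G_0$ be the underlying even group of $G$. It follows that
$I(u)$ contains a simple $G_0$-module $F\not\subseteq J(u')$ with bounded highest
weight.

Such an $F$ is a $G_0$-summand of a bounded tensor power of $E$. The fixed module
$\Ind_{G_0}^G\C$ is projective and injective. It is a subquotient of a finite sum
of tensor powers of $E$, so it is a summand of this sum. By the tensor identity,
$\Ind_{G_0}^GF$ is a summand of a sum of bounded tensor powers of $E$. Thus there is
a $G$-equivariant covariant $\phi:E^{\ot d}\to I(u)$ with $d$ bounded and
$\phi_{L(u')}\ne0$.

By (\ref{eigen}) the eigenvalues of the $x_i$ on $L(u')\ot E^{\ot d}$ have absolute
value at most $R+d$. If $N>R+d+1$ none of them is in $T$. Then $\phi$ lies in
$\mathcal A(u)$ but not in $\mathcal A(u')$.
\end{proof}

This argument does not apply to $u^\natural$, whose length grows with $N$ and whose
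letters reach the ends of $S$. For Lie algebras there is a sharper statement.

\begin{lemma}\label{lie}
Let $v,v'$ be words of the same length $r$, all of whose letters are even and lie
in $S$. Then $\mathcal A(v)\subseteq\mathcal A(v')$ implies $J(v)\subseteq J(v')$.
\end{lemma}
\begin{proof}
Suppose that $J=J(v)$ is not contained in $J'=J(v')$. If the central characters
differ, a central element gives a covariant with $d=0$ that lies in
$\mathcal A(v)$ but not in $\mathcal A(v')$. Otherwise let $M$ be a dominant Verma
module with this central character. Its letters lie in $S$. We use three
classical facts, see \cite{BG}, \cite{Ja}. The module $M$ is projective in
$\mathcal O$. Every homomorphism $M\ot E^{\ot d}\to M$ has the form $\phi_M$. For every
ideal $I\supseteq\Ann M$ we have $I=\Ann(M/IM)$.

We claim that if a simple module $L$ with this central character is a quotient of
$M\ot E^{\ot d}$, then it is a quotient of $\Theta^kM$ for some $k$.

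Identify the span of the classes of Verma modules with letters in $S$ with
$(\C^S)^{\ot r}$. For $a,b\in S$ with $a-b\in\Z$, define $K_{ab}\in\End\C^S$ to be $E_{ab}$
in case (A), and $E_{ab}+E_{-a,-b}$ otherwise. These span a unital associative
algebra $\fk$. Regard $\fk$ as a Lie algebra. The image of its enveloping algebra in
$\End(\C^S)^{\ot r}$ consists of all symmetric tensors in $\fk^{\ot r}$. The operator
that tensors with $E^{\ot d}$, and then discards all Verma modules having a letter
outside $S$, is such a symmetric tensor.

By (\ref{eigen}), $\Theta$ has summands acting on $(\C^S)^{\ot r}$ as each of the
elements $K_{a\pm1,a}$ of the Lie algebra $\fk$. (In case (B) the identity is added to
the summand where $x$ has eigenvalue $0$.) These elements and the $K_{aa}$ generate
$\fk$. Indeed for $a-b\geq1$, the bracket $[K_{a+1,a},K_{ab}]$ equals $K_{a+1,b}$ plus
terms $K_{ij}$ with $|i-j|<a+1-b$, and similarly for the transposes. Moreover
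$K_{aa}$ acts by a scalar on the classes with any given central character.

So the class of the summand of $M\ot E^{\ot d}$ with letters in $S$ is a linear
combination of classes of summands of the modules $\Theta^kM$. All these modules are
projective, and $\dim\Hom(P,L)$ is a linear function of the class of a projective
module $P$. This proves the claim.

By the third fact, $JM\not\subseteq J'M$. Let $L$ be a simple quotient of
$JM/(JM\cap J'M)$. Since $JM$ is a sum of homomorphic images of modules
$M\ot E^{\ot d}$, the claim applies to $L$. By projectivity we obtain a map
$\Theta^kM\to JM$ whose image is not contained in $J'M$. Extend it by zero to a map
$\phi_M:M\ot E^{\ot k}\to M$. The image of $\phi$ lies in $\Ann(M/JM)=J$. For every $l$,
the image of $\phi q^l$ is not contained in $J'$, because $q$ is invertible on
$\Theta^kM$. Therefore $\phi$ maps $\Theta^kL(v')$ onto $L(v')$.

Consequently $\phi\circ(\phi\ot1)$ vanishes on $L(v)$ and maps $\Theta^{2k}L(v')$ onto
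$L(v')$. This covariant has even degree, and $G$ is generated by $-1$ and its identity
component. So it is $G$-equivariant, and gives an element of $\mathcal A(v)$ that is
not in $\mathcal A(v')$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $c>1$ as in Lemma \ref{super}, and $w,\bar w$ as in Lemma \ref{moves}. Suppose
that $I(u)\subseteq I(u')$. Since (\ref{HC}) is compatible with $\sigma$, we have
$I(wu)\subseteq I(wu')$. By (\ref{mono}) and Lemma \ref{insert},
$\mathcal A(u^\natural)\subseteq\mathcal A(u'^{\,\natural})$. Lemma \ref{lie} gives
$J(u^\natural)\subseteq J(u'^{\,\natural})$.

Conversely this last inclusion implies
$J(\bar wu^\natural)\subseteq J(\bar wu'^{\,\natural})$ by Lemma \ref{levi}. By
(\ref{mono}) and Lemma \ref{insert}, $\mathcal A(u)\subseteq\mathcal A(u')$. Lemma
\ref{super} gives $I(u)\subseteq I(u')$.
\end{proof}

\begin{remark}\label{credit}
The connection between $\fq(n)$ and type $B_\infty$ is due to Brundan \cite{Br}.
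Crystal rules for the simple submodules of $L(\la)\ot V$ were obtained in \cite{KS}
for integral weights, and in \cite{BD} for blocks of types $A$ and $C$. Proposition
\ref{top} is a form of these rules which holds for all weights, and which visibly
depends only on the annihilator. Lemma \ref{minpol} refines Sergeev's computation
of central characters \cite{Se}. Minimal polynomials for ordinary classical Lie
algebras were computed by Protsak \cite{Pr}.

Condition (b) of Theorem A is an analog of Vogan's generalized $\tau$-invariant
\cite{V1}. Crystal operators were applied to the primitive ideals of $\fgl(m,n)$ by
Coulembier and Musson \cite{CMu}.

The replacement of an odd letter by a complementary column comes from super
duality and the associated Kazhdan--Lusztig theory \cite{CLW}, \cite{BLW}. There it
is used to compare characters and highest weight categories. Theorem B shows
that it also controls two-sided ideals, and the proof uses no character formula.
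\end{remark}

\end{document}
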